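\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\LL{{\mathbb L}}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\N{\mathcal N}
\def\eps{\varepsilon}
\def\pa{\partial}

\title{A conical interface in the four-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that at low temperature the nearest-neighbor Ising ferromagnet on $\ZZ^4$ has an extremal Gibbs state whose interface is not flat. At all large scales, the interface is close to a cone over a torus, and the state is invariant under no translation. Such a state cannot exist in dimension two and is conjectured not to exist in dimension three.
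\end{abstract}

\section{Introduction}
\subsection{Gibbs states and interfaces}
Consider spins $\sigma_u=\pm1$ on the lattice $\LL^d=(\ZZ+\frac12)^d$. A nearest-neighbor edge is \emph{broken} if its two spins differ. Given a finite set $\Lambda$ and a subset $K$ of its outer boundary $\pa\Lambda$, we put minus spins on $K$ and plus spins on $\pa\Lambda\setminus K$. The Ising measure is then
\begin{equation}\label{eq:ising}
\mu^K_\Lambda(\sigma)=\frac{1}{Z^K_\Lambda}\,e^{-2\beta H^K(\sigma)},
\end{equation}
where $H^K(\sigma)$ counts the broken edges with an endpoint in $\Lambda$. A Gibbs state is a measure on $\{\pm1\}^{\LL^d}$ whose conditional laws in finite sets are given by \eqref{eq:ising}. The extremal Gibbs states describe the possible macroscopic states of the system (see \cite{FV}).

In dimension two, there are no extremal states besides the pure phases $\mu^+$ and $\mu^-$ (Aizenman \cite{Ai}, Higuchi \cite{Hi}). In any dimension, translation invariant states are mixtures of these two (Bodineau \cite{Bo}). For $d\geq3$ and $\beta$ large, Dobrushin \cite{Do} found states in which the phases coexist along a coordinate hyperplane (see also van Beijeren \cite{vB}). These are conjectured to be the only other extremal states when $d=3$. For $d\geq4$ there are also rigid diagonal interfaces (Messager and Miracle-Sol\'e \cite{MM}), and Jiang and Lang \cite{JL} recently proved that the Dobrushin interface is rigid up to the critical temperature. We refer to \cite{AGP} for sloped interfaces in height function models, and to \cite{DS,Co} for reviews of the classification problem, which is open for all $d\geq 3$.

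In all these examples the interface is a hyperplane, and it is natural to ask whether this must be so. Curved interfaces can be forced in a finite box, where they are governed by a Plateau problem (Cerf and Pisztora \cite{CP}). But a smooth surface looks flat on the scale of the lattice. A non-flat Gibbs state calls for a singularity which persists on every scale between the size of the box and the lattice spacing. In this paper we show that this happens in dimension four.

\subsection{The cone}
In the isotropic continuum theory, nothing of the kind exists below dimension eight. The first non-flat area minimizing cone is the Simons cone in $\RR^8$ \cite{BDG}, and minimizers of the Allen--Cahn energy are one-dimensional for $d\leq7$ \cite{Sa}. On the other hand, Morgan \cite{Mo} constructed an anisotropic surface tension for which the cone over the Clifford torus in $\RR^4$ is minimizing. We will use a polyhedral version of that cone. In our case, however, the surface tension cannot be chosen and is not known explicitly, and thermal fluctuations have to be controlled.

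For $u=(x_1,\dots,x_4)\in\LL^4$, let $s_i$ be the sign of $x_i$ and set
\begin{equation}\label{eq:omega}
\omega_u=\tfrac12\,(s_1s_2+s_2s_3+s_3s_4-s_4s_1).
\end{equation}
Thus $\omega_u=+1$ if the sequence $(s_1,\dots,s_4)$ is monotone, and $\omega_u=-1$ otherwise. (This Boolean function is known in complexity theory from the work of Ambainis \cite{Am}.) Each phase of $\omega$ fills a ring of eight orthants, and the two rings are separated by a cone over a torus. Since $\omega$ changes sign at most once on each lattice line, it is a ground state.

\subsection{The role of entropy}
Let us explain informally why a Peierls argument is not enough. In the orthant where all $x_i$ are positive, the plus phase is bounded by the facets $x_2=0$ and $x_3=0$. The edge where they meet can be filled with minus spins, and a filling of given thickness can extend all the way to the apex at no cost in energy. At distance $R$ from the apex, one expects thermal effects to produce a filling of thickness $cR$, for some small $c>0$. If it extended inward, the cone would be destroyed.

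What prevents this is entropy. In each plane parallel to $(x_1,x_4)$, the filling is bounded by a monotone lattice path across a quadrant, and very few such paths come near the corner. The same effect rounds the corners of the low temperature crystal \cite{CK}.

There is a second difficulty. A displacement of a facet by $o(R)$ is invisible at scale $R$, but is fatal at smaller scales. We must therefore show that the facets do not move by even one lattice unit. This requires free energy estimates with errors of order $R^2$, for an interface of area $R^3$.

\section{Main results and outline of the paper}
Let $Q_R=\LL^d\cap(-R,R)^d$, the dimension being clear from the context. For an integer $L$, we denote by $\mu_L$ the Ising measure in $Q_L\subset\LL^4$ with boundary condition $\omega$.

\begin{theorem}\label{thm:main}
There exist constants $\beta_0$ and $C$ such that the following holds for $\beta\geq\beta_0$. Let $\mu$ be any limit point of $\mu_L$ as $L\to\infty$. Then $\mu$-almost surely
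\begin{equation}\label{eq:main}
\limsup_{R\to\infty}\frac{|\{u\in S\cap Q_R\,;\,\sigma_u\neq\omega_u\}|}{|S\cap Q_R|}\leq C\beta^{-12},
\end{equation}
both for $S=\LL^4$ and for every lattice hyperplane $S=\{x_i=k\}$.
\end{theorem}

The case $S=\LL^4$ gives the macroscopic shape of the interface. The hyperplanes $x_i=\pm\frac12$ show that the facets sit exactly where those of $\omega$ do. We deduce:

\begin{corollary}\label{cor:main}
For $\beta$ large, the Ising model on $\ZZ^4$ has an extremal Gibbs state which satisfies \eqref{eq:main} almost surely. This state is not invariant under any nonzero translation. Almost surely, the configuration differs from every constant configuration, and from every configuration with a flat interface, on a set of lower density at least $\frac12-C\beta^{-12}$.
\end{corollary}

We are not aware of a published example of a non-flat extremal state of the nearest-neighbor model on $\ZZ^d$. If the conjecture recalled above is true, four is the smallest dimension in which one exists. The exponent $12$ has no significance. Our counting of paths is specific to $d=4$, and we make no claim about the cylinders over $\omega$ in higher dimensions.

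\vspace{10pt}

Section \ref{sec:prel} contains a comparison principle and some contour estimates. In Section \ref{sec:proof}, we derive Theorem \ref{thm:main} from two propositions by induction on the scale. Both rely on an estimate for a single layer of spins, which is established in Section \ref{sec:layer}. They are proved in Sections \ref{sec:energy} and \ref{sec:entropy}.

Apart from standard facts on the Ising and random-cluster models (Peierls estimate, FKG inequality, Edwards--Sokal coupling, extremal decomposition; see \cite{FV,Gr}), we only need the four functions theorem \cite{AD}: if nonnegative functions on $\{\pm1\}^\Lambda$ satisfy $f_1(\sigma)f_2(\tau)\leq f_3(\sigma\wedge\tau)f_4(\sigma\vee\tau)$ for all $\sigma,\tau$, then $\sum f_1\sum f_2\leq\sum f_3\sum f_4$.

\section{Preliminaries}\label{sec:prel}
The constants $C,c>0$ do not depend on $\beta$, $R$ or $L$. We always take $\beta$ large, and then $R$ large depending on $\beta$. An event is \emph{negligible} (at scale $R$) if its $\mu_L$-probability is at most $Ce^{-cR}$. We set
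$$\delta=\beta^{-12},\qquad \eps=e^{-\beta/30}.$$
We write $Z^+_\Lambda$, $\mu^+_\Lambda$ when $K=\emptyset$, and $Z^K_\Lambda(\B)=Z^K_\Lambda\,\mu^K_\Lambda(\B)$. By the Peierls estimate, $\mu^+_\Lambda(\sigma_u=-1)\leq\eps$ for $d=3,4$. Finally, $\nu_T$ denotes the number of minus spins in a set $T$.

\subsection{Symmetries of the cone}
Put $x_{i+4}=-x_i$, with indices modulo $8$. The plus set of $\omega$ is then the union of the eight sets $\{x_{i-1},x_i,x_{i+1}>0\}$. A \emph{frame} is one of the sixteen coordinate systems
$$(x,y,z,h)=(x_{i\mp1},\,x_{i\pm1},\,x_{i\pm2},\,x_i).$$
Changes of frame preserve $\omega$ and $\mu_L$. We call $h$ the height and denote by $\pi$ the projection $(x,y,z,h)\mapsto(x,y,z)$. Intervals of heights are understood in $\ZZ+\frac12$. For $\lambda\geq0$, we define two subsets of $\LL^3$:
\begin{align*}
P_\lambda&=\{y>\lambda,\ z>\lambda\}\cup\{x>\lambda,\ y>\lambda\}\cup\{x>\lambda,\ z<-\lambda\},\\
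T_\lambda&=P_\lambda\cap\{x\geq-\lambda,\ y\geq-\lambda\}.
\end{align*}
In the half-space $h>0$, the plus set of $\omega$ is $P_0\times(0,\infty)$. It rests on a facet above $T_0=\{x,y>0\}$.

We extend each configuration by $\omega$ outside $Q_L$, and we let $M$ be the set of sites joined to $\LL^4\setminus Q_L$ by a path of minus spins. The map $(x_1,x_2,x_3,x_4)\mapsto(x_1,-x_2,x_3,-x_4)$ turns $\omega$ into $-\omega$, so it will be enough to keep $M$ out of the plus set.

\begin{definition}
We say that $M$ is $(R,\lambda,\gamma)$-thin if, in every frame,
$$\big|\pi\big(M\cap Q_R\cap(P_\lambda\times(0,\infty))\big)\big|\leq\gamma R^3.$$
\end{definition}

\subsection{A comparison principle}
\begin{lemma}\label{lem:cp}
Let $\Lambda\subset\LL^4$ be finite, with $\omega=+1$ on $\Lambda\setminus Q_L$, and let $K\subset\pa\Lambda$. Conditionally on $M\cap\pa\Lambda\subset K$, the set $M\cap\Lambda$ is stochastically smaller than the set of sites of $\Lambda$ joined to $K$ by a minus path under $\mu^K_\Lambda$.
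\end{lemma}

\begin{proof}
Let $U$ be the union of the minus clusters which meet $\pa\Lambda\setminus K$. The conditioning event is $\{U\subset Q_L\}$. We condition further on $U$ and on the spins outside $\Lambda$. The spins in $\Lambda'=(\Lambda\cap Q_L)\setminus(U\cup\pa U)$ then form an Ising model whose boundary condition is plus, except possibly on $K$. By the FKG inequality, the configuration equal to $\sigma$ on $\Lambda'$ and to $+1$ on $\Lambda\setminus\Lambda'$ dominates $\mu^K_\Lambda$. Since $M$ is disjoint from $U\cup\pa U$ and from $\Lambda\setminus Q_L$, every site of $M\cap\Lambda$ is joined to $K$ by a minus path in $\Lambda'$.
\end{proof}

\subsection{Contour estimates}
Here $d=3$ or $4$. A set $\Lambda$ is \emph{regular} if its diameter is at most $30R$, its complement is connected, and $\pa\Lambda$ is covered by $20$ coordinate hyperplanes. We identify a set $A\subset\Lambda$ with the configuration whose minus set in $\Lambda$ is $A$.

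Extend a configuration $\sigma$ with boundary condition $K$ by $+1$ outside $\Lambda\cup\pa\Lambda$. Two broken edges are adjacent if they lie on a common unit square. A connected component of broken edges is a \emph{closed contour} if all their endpoints are in $\Lambda$. It meets each square in an even number of edges, so it is the edge boundary of a subset of $\Lambda$, called its interior.

Let $\sigma'$ be the configuration with plus boundary condition whose broken edges are the closed contours of $\sigma$, and let $A=A(\sigma)$ be the minus set of $\sigma\sigma'$ in $\Lambda$. Then $\sigma\mapsto(A,\sigma')$ is injective, and
$$H^K(\sigma)=H^K(A)+H^\emptyset(\sigma'),\qquad \nu_T(\sigma)\leq|A\cap T|+\nu_\Lambda(\sigma').$$
The set $A$ contains all sites joined to $K$ by a minus path. It is also \emph{anchored}: the endpoints of the edges between $A$ and $\Lambda\setminus A$ are joined to $\pa\Lambda$ through one another, by steps of length one in the sup norm. Note that this property does not involve $K$.

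\begin{lemma}\label{lem:cont}
Let $\Lambda$ be regular and let $\A$ be a family of anchored sets.
\begin{itemize}
\item[(i)] For any event $\B$,
$$Z^K_\Lambda(A\in\A,\ \sigma'\in\B)\leq Z^+_\Lambda\,\mu^+_\Lambda(\B)\sum_{A\in\A}e^{-2\beta H^K(A)}.$$
\item[(ii)] If there are $\N$ sets $A$ without closed contours such that $H^K(A)=E\leq CR^{d-1}$, then $Z^K_\Lambda\geq\N Z^+_\Lambda\exp(-2\beta E-C\eps R^{d-1})$.
\item[(iii)] Let $X\geq0$ be a function on $\A$ with $H^K(A)\leq X(A)+CR^{d-1}$. Assume that there is an injective map which assigns to each $A\in\A$ a set of at most $2X(A)$ of its broken edges. Then
$$\sum_{A\in\A}e^{-\beta X(A)}\leq\exp(\eps R^{d-1}).$$
\end{itemize}
\end{lemma}

We will also need the following bound, whose proof is given in the appendix:

\begin{lemma}\label{lem:bub}
If $B\subset\LL^3$ is regular and $V\geq2\eps R^3$, then $\mu^+_B(\nu_B\geq V)\leq\exp(-V^{2/3}/2)$.
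\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:cont}]
Part (i) follows from the decomposition. For (ii), we combine each set $A$ with all the $\sigma'$ which are plus within distance $2$ of $\pa\Lambda$ and of the broken edges of $A$. The resulting configurations have decomposition $(A,\sigma')$, so they are distinct. By the FKG inequality, the constraint on $\sigma'$ has $\mu^+_\Lambda$-probability at least $(1-\eps)^{CR^{d-1}}$.

For (iii), note that $\pa\Lambda$ lies in a connected set of at most $CR^{d-1}$ sites. As $A$ is anchored, some walk of length at most $C_1(X+R^{d-1})$, started at a fixed site, visits the endpoints of all its broken edges. The $m\leq2X$ selected edges can thus be recorded by their directions and by successive displacements $v_1,\dots,v_m\in\ZZ^d$, with $\sum|v_i|_1\leq C_1(X+R^{d-1})$. With $t=e^{-\beta/20}$, we get
$$e^{-\beta X}\leq e^{C_1tR^{d-1}}\prod_{i=1}^m e^{-\beta/4-t|v_i|_1}.$$
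The sum of one factor over $v_i$ and the direction is at most $d(3/t)^de^{-\beta/4}\leq\frac12$. The total is therefore at most $2e^{C_1tR^{d-1}}\leq e^{\eps R^{d-1}}$.
\end{proof}

A \emph{segment} of $\Lambda$ is a maximal run of consecutive sites of $\Lambda$ on a lattice line. It has two ends in $\pa\Lambda$, and each edge meeting $\Lambda$ belongs to exactly one segment. Given $W\subset\pa\Lambda$, a segment is \emph{free} if neither end is in $W$. We call $(\Lambda,W)$ a \emph{walled domain} if $\Lambda$ is regular, no segment has both ends in $W$, and every site lies on a free segment.

In a walled domain, the excess $X(A)=H^W(A)-H^W(\emptyset)$ is a sum of nonnegative contributions of the segments. A free segment contributes all its broken edges, hence at least $2$ if it meets $A$. These edges determine $A$, so Lemma \ref{lem:cont} (iii) gives
\begin{equation}\label{eq:wall}
\sum_{A\text{ anchored}}e^{-\beta X(A)}\leq\exp(\eps R^{d-1}).
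\end{equation}

\subsection{From volumes to projections}
We will use twice the following remark. If $\gamma\geq\eps$, the number of subsets of size at most $\gamma R^{d-1}$ in a set of size $CR^{d-1}$ is bounded by
\begin{equation}\label{eq:subsets}
\eps^{-\gamma R^{d-1}}(1+\eps)^{CR^{d-1}}\leq\exp(C\beta\gamma R^{d-1}).
\end{equation}
An \emph{octant} is a product of three half-lines in $\LL^3$, with vertex in $[-R/2,R/2]^3$.

\begin{lemma}\label{lem:proj}
Let $2R\leq L$ and $\gamma\geq\eps$, and let $O$ be an octant. Outside a negligible event, the following holds for all heights $|k|<R$. If
$$|M\cap Q_{2R}\cap(O\times\{k\})|\leq\gamma R^3\quad\mbox{and}\quad|M\cap Q_{2R}\cap(O\times(k,\infty))|\leq\gamma R^4,$$
then $|\pi(M\cap Q_R\cap(O\times[k,\infty)))|\leq C\gamma R^3$.
\end{lemma}

\begin{lemma}\label{lem:thin}
Let $2R\leq L$, $0\leq\lambda\leq R/10$ and $\gamma\geq\eps$. Assume that in every frame
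\begin{itemize}
\item[(a)] $|M\cap Q_{2R}\cap(T_\lambda\times\{k\})|\leq\gamma R^3$ for all $k>0$,
\item[(b)] $|M\cap Q_{2R}\cap(P_\lambda\times(0,\lambda])|\leq\gamma R^4$.
\end{itemize}
Then, outside a negligible event, $M$ is $(R,\lambda,C\gamma)$-thin.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:proj}]
For an integer $s\in[R,2R-1]$, let $\Lambda=Q_s\cap(O\times(k,\infty))$, and let $W$ consist of the three faces of $\pa\Lambda$ which do not project into $O$. This is a walled domain whose vertical segments are free. By averaging, there is an $s$ such that $D=M\cap(\pa\Lambda\setminus W)$ has at most $3\gamma R^3$ sites.

Fix $k$, $s$ and $D$. Changing one boundary spin changes the energy by at most $8$. Lemma \ref{lem:cont} (i), (ii) and \eqref{eq:wall} thus give
$$\mu^{W\cup D}_\Lambda\big(X(A)\geq C_2\gamma R^3\big)\leq\exp\big(32\beta|D|+C\eps R^3-C_2\beta\gamma R^3\big).$$
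We have $|\pi(A)|\leq X(A)$. It remains to apply Lemma \ref{lem:cp} and to sum over $k$, $s$ and $D$, using \eqref{eq:subsets} and taking $C_2$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
Let $\Pi_i=\{x_{i-1},x_i,x_{i+1}>\lambda\}$. Since $T_\lambda\supset\{x,y>\lambda\}$, assumption (a) gives $|M\cap Q_{2R}\cap\Pi_i|\leq C\gamma R^4$ for all $i$. We work in the frame $(x_{-1},x_1,x_2,x_0)$, where $P_\lambda\times(\lambda,\infty)=\Pi_{-1}\cup\Pi_0\cup\Pi_1$. Together with (b), this yields
$$|M\cap Q_{2R}\cap(P_\lambda\times(0,\infty))|\leq C\gamma R^4.$$
The set $T_\lambda$ is the union of the three octants
\begin{gather*}
\{x\geq-\lambda,\ y>\lambda,\ z>\lambda\},\qquad\{x>\lambda,\ y\geq-\lambda,\ z<-\lambda\},\\
\{x>\lambda,\ y>\lambda,\ z\geq-\lambda\},
\end{gather*}
to which Lemma \ref{lem:proj} applies with $k=\frac12$. The rest of $P_\lambda$ consists of
$$\{x<-\lambda,\ y>\lambda,\ z>\lambda\}\quad\mbox{and}\quad\{x>\lambda,\ y<-\lambda,\ z<-\lambda\}.$$
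The full vertical cylinders over these two octants are $\Pi_2$ and $\Pi_{-2}$. So Lemma \ref{lem:proj} applies to them with some $k\in(-R,0)$, found by averaging.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
The induction alternates between two steps. The first one uses energy. It improves $\gamma$, at the price of a small increase of $\lambda$.

\begin{proposition}\label{prop:energy}
Let $R$ be an integer with $10R\leq L$, and let $0\leq\lambda\leq R/\beta$ and $\beta^{-48}\leq\gamma\leq\beta^{-14}$.
\begin{itemize}
\item[(i)] Outside a negligible event, if $M$ is $(10R,\lambda,\gamma)$-thin, then it is $(R/2,\,\lambda+\beta^{-13}R,\,C\gamma/\beta)$-thin.
\item[(ii)] Outside an event negligible at scale $L$, $M$ is $(L/2,\,\beta^{-13}L,\,C\beta^{-49})$-thin.
\end{itemize}
\end{proposition}

The second one uses entropy, and brings $\lambda$ back to zero.

\begin{proposition}\label{prop:entropy}
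Let $R$ be an integer with $20R\leq L$. Outside a negligible event, if $M$ is $(20R,\,20\delta R,\,\delta^4)$-thin, then it is $(R/100,\,0,\,\beta^{-14})$-thin.
\end{proposition}

The point is that $\beta^{-14}$ is much smaller than the trivial bound $C\delta=C\beta^{-12}$. We first show how these propositions imply our results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\theta^{-1}=2000\cdot20^{68}$ and $\rho_j=\theta^{-j}$. Let $E_j$ be the event that $M$ is $(\rho_j,\delta\rho_j,\delta^4)$-thin. If $j_L$ is the largest index with $\rho_{j_L}\leq L/2$, then Proposition \ref{prop:energy} (ii) shows that $E_{j_L}$ holds outside a negligible event.

Assume that $E_j$ holds, with $j\leq j_L$ large. We apply Proposition \ref{prop:entropy} once, and then Proposition \ref{prop:energy} (i) $68$ times. Each of these $68$ steps divides the radius by $20$ and allows us to replace $\gamma$ by $\beta^{-1/2}\gamma$. We end with radius $\rho_{j-1}$ and $\gamma=\beta^{-48}=\delta^4$. Throughout, $\lambda\leq68\beta^{-13}\rho_j\leq\delta\rho_{j-1}$, because $\theta$ does not depend on $\beta$. Hence $\mu_L(E_j\setminus E_{j-1})\leq Ce^{-c\rho_j}$, and for $j_0$ large
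\begin{equation}\label{eq:all}
\mu_L\big(E_j\mbox{ holds for all }j_0\leq j\leq j_L\big)\geq1-Ce^{-c\rho_{j_0}}.
\end{equation}
We have $|(P_0\setminus P_{\delta\rho})\cap Q_\rho|\leq C\delta\rho^3$. On the event in \eqref{eq:all}, the set $M\cap\{\omega=+1\}$ therefore has density at most $C\delta$ in $S\cap Q_R$, for every $S$ as in the theorem and all $R\in[\rho_{j_0},\rho_{j_L}]$.

Given $M$, the spins in $Q_L\setminus(M\cup\pa M)$ have plus boundary condition. So the set of minus sites outside $M$ is stochastically smaller than the minus set under $\mu^+$. Since $\mu^+$ is mixing, the density of the latter in $S\cap Q_R$ converges almost surely to $\mu^+(\sigma_u=-1)\leq\eps$.

The same statements hold with the signs exchanged. For fixed $S$, it follows that the $\mu_L$-probability that the ratio in \eqref{eq:main} exceeds $C\delta$ for some $R\in[R_1,R_2]$ is at most $\eta(R_1)$ for all large $L$. Here $\eta$ does not depend on $R_2$, and $\eta(R_1)\to0$ as $R_1\to\infty$. This event depends on finitely many spins, so the bound holds for $\mu$. We conclude by letting $R_2\to\infty$ and then $R_1\to\infty$.
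\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The limit $\mu$ is a Gibbs state, and almost all of its extremal components satisfy \eqref{eq:main} almost surely. Suppose that such a component is invariant under a translation $v\neq0$, say with $v_1>0$. We apply \eqref{eq:main} to $\sigma(\cdot+v)$ on $S=\{x_1=-\frac12\}$, and to $\sigma$ on $S+v$. This shows that $\omega$ and $\omega(\cdot+v)$ differ on a subset of $S$ of density at most $2C\beta^{-12}$. By \eqref{eq:omega} this density is $\frac12$, a contradiction.

Finally, $\omega$ is even and has mean zero. It thus differs from any constant or half-space configuration on a set of density $\frac12$, which gives the last claim.
\end{proof}

\section{Control of a single layer}\label{sec:layer}
\subsection{Reduction to dimension three}
The next lemma compares one layer of a four-dimensional system with a three-dimensional Ising model. It combines van Beijeren's folding \cite{vB} with the four functions theorem. Related inequalities for the free energy of a step go back to \cite{BFL,BEF}.

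\begin{lemma}\label{lem:peel}
Let $T\subset B\subset\LL^3$ be finite, let $I$ be a finite interval of heights, and let $k\in I$ and $\Lambda=B\times I$. Assume that $K\subset\pa\Lambda$ contains the top face, the bottom face and all lateral sites of height less than $k$. Let $K_0\subset\pa B$ be its section at height $k$, and let $K'=K\cup(\pa B\times\{k\})$. If $V\geq4\eps|B|$, then
$$\frac{Z^K_\Lambda(\nu_{T\times\{k\}}\geq4V)}{Z^{K'}_\Lambda}\leq4\,\frac{Z^{K_0}_B(\nu_T\geq V)}{Z^+_B}.$$
\end{lemma}

\begin{proof}
We write $\nu=\nu_{T\times\{k\}}$ and take an interval $I'\supset I$ symmetric about $k$. For $F\subset\pa B$, let $Y^F$ be the partition function in $B\times I'$ with the following boundary condition: plus above height $k$, minus below height $k$, and minus exactly on $F$ at height $k$. We claim that
\begin{equation}\label{eq:fold}
Y^F(\nu\geq2V)\leq2\,Y^\emptyset\,Z^F_B(\nu_T\geq V)/Z^+_B.
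\end{equation}

Let $\bar u$ be the mirror image of $u$ in the layer $k$, and let $U$ be the set of sites $u$ above the layer with $\sigma_u=\sigma_{\bar u}$. It contains no boundary site. If $u\notin U$ is above the layer and $v$ is in $U$ or in the layer, then $\sigma_u\sigma_v+\sigma_{\bar u}\sigma_{\bar v}=0$. Hence, for any event $\B$ in the layer,
$$Y^F(\B)=\sum_Uc(U)\,Z_U^F(\B).$$
Here $c(U)\geq0$ does not depend on $F$ or $\B$, and $Z^F_U$ is the partition function of a ferromagnet on $B\cup U$. This ferromagnet has coupling $\beta$ on the edges of the layer, coupling $2\beta$ on the edges which meet $U$, and boundary condition $F$ on $\pa B$.

Let $\phi_U$ be its random-cluster measure, wired on $\pa B$. Let $\mathcal D$ be the event that the open edges of the layer do not connect $F$ to $\pa B\setminus F$, and leave at least $2V$ sites of $T$ unconnected to $\pa B\setminus F$. The Edwards--Sokal coupling gives
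$$Z^F_U(\nu\geq2V)\leq Z^\emptyset_U\,\phi_U(\mathcal D).$$
Since $\mathcal D$ is decreasing, $\phi_U(\mathcal D)\leq\phi_\emptyset(\mathcal D)$. Now take $U=\emptyset$ and color the clusters of a configuration in $\mathcal D$. Those which meet $F$ are minus, and those which do not meet $\pa B$ have independent fair signs. So $\nu_T\geq V$ with probability at least $\frac12$, and
$$\phi_\emptyset(\mathcal D)\leq2\,Z^F_B(\nu_T\geq V)/Z^+_B.$$
Summing over $U$ proves \eqref{eq:fold}.

For $F=\emptyset$, \eqref{eq:fold} and Markov's inequality give $Y^\emptyset(\nu\geq2V)\leq\frac12Y^\emptyset$. Let $\B$ be the event that $T\times\{k\}$ has fewer than $2V$ plus spins. Reflecting and flipping all spins, we obtain $Y^{\pa B}(\B)\geq\frac12Y^\emptyset$.

Let $\sigma$ be a configuration counted in $Z^K_\Lambda(\nu\geq4V)$. We extend it, together with its boundary condition, by minus spins at the heights outside $I$. This does not change its energy. Let $\tau$ be counted in $Y^{\pa B}(\B)$. Then $\sigma\wedge\tau$ is counted in $Z^{K'}_\Lambda$, and $\sigma\vee\tau$ is counted in $Y^{K_0}(\nu\geq2V)$. Together they have no more broken edges than $\sigma$ and $\tau$. The four functions theorem yields
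$$Z^K_\Lambda(\nu\geq4V)\,Y^{\pa B}(\B)\leq Z^{K'}_\Lambda\,Y^{K_0}(\nu\geq2V),$$
and \eqref{eq:fold} completes the proof.
\end{proof}

\subsection{Sliding the boundary condition}
To use Lemma \ref{lem:peel}, we need $\log(Z^{K'}_\Lambda/Z^K_\Lambda)$ up to a small multiple of $R^2$, while Lemma \ref{lem:cont} has errors of order $\eps R^3$. We get around this by lowering the boundary condition $J$ times and selecting a step which is no worse than the average.

Let $1\leq J\leq R$ and $0\leq n\leq R$ be integers. Let $(B,W)$ be a walled domain with $B\subset Q_{2R}\subset\LL^3$, and let $\Gamma\subset\pa B\setminus W$. We use the following notation.
\begin{itemize}
\item $w_\Gamma$ is the number of segments of $B$ with exactly one end in $W\cup\Gamma$, and $X_\Gamma(A)=H^{W\cup\Gamma}(A)-w_\Gamma$. Thus $X_\emptyset$ is the excess $X$.
\item A set $A\subset B$ is \emph{taut} if, with the boundary condition $W\cup\Gamma$, each segment has at most one broken edge. We let $\N$ be the number of sequences $A_1\supset\dots\supset A_J$ of taut sets, and assume that $\N\geq1$.
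\item $D$ is the random set of those $u\in\pa B\setminus W$ such that $M$ meets $\{u\}\times(0,10R)$ if $u\notin\Gamma$, or meets $\{u\}\times(n,10R)$ if $u\in\Gamma$.
\end{itemize}

\begin{proposition}\label{prop:slide}
Assume that $\omega=+1$ on $(B\times(-R,10R))\setminus Q_L$. Let $T\subset B$, $\gamma\geq\eps$ and $V\geq\sqrt\eps R^3$. Then
\begin{multline}\label{eq:slide}
\mu_L\Big(|D|\leq\gamma R^2,\ \max_{0<k<R}|M\cap(T\times\{k\})|\geq4V\Big)\\
\leq\N^{-1/J}\exp\Big(C\beta\,\frac{\gamma R^3+n|\Gamma|}{J}\Big)\,G,
\end{multline}
where
$$G=\sum_{A\subset B\text{ anchored}}e^{-2\beta X_\Gamma(A)}\Big(\mathbf 1_{\{|A\cap T|\geq V/2\}}+e^{-V^{2/3}/4}\Big).$$
\end{proposition}

\begin{proof}
By \eqref{eq:subsets}, it is enough to consider fixed values of $D$ and $k$. Let $\Lambda=B\times(-J,8R)$. For $0\leq j\leq J$, let $K_j$ consist of the top and bottom faces of $\pa\Lambda$ and of its sites in
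$$\big(\pa B\times\{h<-j\}\big)\cup\big((W\cup D)\times\RR\big)\cup\big(\Gamma\times\{h<n\}\big).$$
We write $Z_j=Z^{K_j}_\Lambda$, and first prove that
\begin{equation}\label{eq:ratio}
Z_0/Z_J\leq\N^{-1}\exp\big(2\beta Jw_\Gamma+C\beta(\gamma R^3+n|\Gamma|)\big).
\end{equation}
The last term covers the effect of changing $C|D|R+n|\Gamma|$ boundary spins, so for \eqref{eq:ratio} we may assume that $D=\emptyset$ and $n=0$.

We place a sequence $A_1\supset\dots\supset A_J$ of taut sets in the layers of negative height, starting from the bottom, and plus spins above. For the boundary condition $K_J$, this configuration has energy $Jw_\Gamma+8Rw_\emptyset+2|B|$. It has no closed contour, since that would break two edges of some horizontal segment. By Lemma \ref{lem:cont} (ii),
\begin{equation}\label{eq:lower}
Z_J\geq\N Z^+_\Lambda\exp\big(-2\beta(Jw_\Gamma+8Rw_\emptyset+2|B|)-C\eps R^3\big).
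\end{equation}

Next, take $A\subset\Lambda$, with sections $A^h\subset B$, and the boundary condition $K_0$. Let $\Sigma$ be the sum of $\sum_{h>0}X(A^h)$ and of the number of broken horizontal edges of negative height. Segments of $B$ have at most $4R$ sites, so $|A^h|\leq2RX(A^h)$. One of the $8R$ layers of positive height therefore has $|A^h|\leq\Sigma/4$. Each column through a plus site of that layer has at least two broken edges. Hence
$$X'(A):=H^{K_0}(A)-8Rw_\emptyset-2|B|\geq\Sigma/2.$$
The set $A$ is determined by its broken edges on the free segments of positive height and its broken horizontal edges of negative height. There are at most $\Sigma\leq2X'(A)$ of these. Lemma \ref{lem:cont} (i) and (iii) give
$$Z_0\leq Z^+_\Lambda\exp\big(-2\beta(8Rw_\emptyset+2|B|)+\eps R^3\big),$$
which together with \eqref{eq:lower} proves \eqref{eq:ratio}.

We return to the given $D$ and $n$, and choose $1\leq j\leq J$ with $Z_{j-1}/Z_j\leq(Z_0/Z_J)^{1/J}$. We translate $(\Lambda,K_j)$ upward so that the layer $-j+\frac12$ arrives at height $k$. The translated cylinder lies in $B\times(-R,10R)$. Its plus boundary sites have positive height, and height greater than $n$ if they lie over $\Gamma$. They do not lie over $W\cup D$, so they are not in $M$. Lemmas \ref{lem:cp} and \ref{lem:peel} now bound the probability under consideration by
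$$4\,(Z_0/Z_J)^{1/J}\,Z_B^{W\cup\Gamma\cup D}(\nu_T\geq V)/Z^+_B.$$
Replacing the boundary condition by $W\cup\Gamma$ costs a factor $e^{C\beta|D|}$. Lemma \ref{lem:cont} (i) and Lemma \ref{lem:bub} give $Z_B^{W\cup\Gamma}(\nu_T\geq V)\leq Z^+_Be^{-2\beta w_\Gamma}G$. We conclude with \eqref{eq:ratio}.
\end{proof}

\section{The energy step: Proof of Proposition \ref{prop:energy}}\label{sec:energy}
For an integer $s\in[R,2R)$, we take
$$B=P_\lambda\cap Q_s,\qquad W=\pa B\setminus P_\lambda.$$
The set $P_\lambda$ meets each lattice line in a half-line, the whole line or not at all. Moreover, each of its three parts is a union of whole lines. So $(B,W)$ is a walled domain. We set
$$a=\beta^{-13}R,\qquad\lambda'=\lambda+a,\qquad T=B\cap T_{\lambda'}.$$
The following inequality plays the role of the superlinear estimate in De Giorgi's iteration.

\begin{lemma}\label{lem:iso}
Every $A\subset B$ with excess $X$ satisfies
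$$|A|\leq2RX\quad\mbox{and}\quad|A\cap T|\leq CX\big(\lambda'+X/a+\sqrt X\big).$$
\end{lemma}

\begin{proof}
At most $X/2$ free segments meet $A$, which gives the first bound. For the second one, $T$ is covered by the three slabs
\begin{gather*}
\{|x|\leq\lambda',\ y>\lambda,\ z>\lambda\},\qquad\{|y|\leq\lambda',\ x>\lambda,\ z<-\lambda\},\\
\{|z|\leq\lambda,\ x>\lambda,\ y>\lambda\},
\end{gather*}
the set $\{x>\lambda,\ y>\lambda',\ z>\lambda\}$, and the image of this set under the symmetry $(x,y,z)\mapsto(y,x,-z)$ of $B$. Each slab is crossed in its short direction by free segments, so it contains at most $C\lambda'X$ sites of $A$.

For $t>\lambda$, let $A_t=A\cap\{x>\lambda,\ y=t,\ z>\lambda\}$. The segments through $A_t$ in the directions $x$ and $z$ are free. If $m_t$ is their number, we have $|A_t|\leq m_t^2$ and $\sum m_t\leq X$. In particular $m_{t_0}\leq2X/a$ for some $t_0\in(\lambda,\lambda')$.

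Let $t>t_0$. A segment in the direction $y$ which meets $A_t$ but not $A_{t_0}$ has at least three broken edges, because its lower end is in $W$. There are at most $X/2$ such segments, so $|A_t|\leq(2X/a)^2+X$. Therefore
$$\sum_{t>\lambda'}|A_t|\leq\sum_{t>\lambda'}m_t|A_t|^{1/2}\leq X\big(2X/a+\sqrt X\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
(i) We use Proposition \ref{prop:slide} with $\Gamma=\emptyset$, $n=0$ and $J=R$. The empty set is taut, so $\N\geq1$. As $s$ varies, the sets $\pa B\setminus W$ are disjoint subsets of $P_\lambda\cap Q_{2R}$. If $M$ is $(10R,\lambda,\gamma)$-thin, there is thus an $s$ with $|D|\leq1000\gamma R^2$. The right-hand side of \eqref{eq:slide} is then at most $e^{C_3\beta\gamma R^2}G$.

Let $X_0=(C_3+2)\gamma R^2$. Recall that $\gamma\leq\beta^{-14}$ and $\lambda'\leq2R/\beta$. By Lemma \ref{lem:iso}, if $X(A)\leq X_0$ then $|A\cap T|<V/2$, where $V=C_4\beta^{-1}\gamma R^3$. Using \eqref{eq:wall}, we obtain
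$$G\leq e^{\eps R^2}\big(e^{-\beta X_0}+e^{-V^{2/3}/4}\big).$$
Since $V^{2/3}\geq\beta^4\gamma R^2$, the right-hand side of \eqref{eq:slide} is at most $e^{-\gamma R^2}$. The same argument applies with $B$ in place of $T$ and $V=C_4\gamma R^3$.

We sum over $s$ and the frames. Outside a negligible event, we find that for $0<k<R$
\begin{align*}
|M\cap Q_R\cap(T_{\lambda'}\times\{k\})|&\leq C\beta^{-1}\gamma R^3,\\
|M\cap Q_R\cap(P_{\lambda'}\times\{k\})|&\leq C\gamma R^3.
\end{align*}
The sum of the second bound over $0<k\leq\lambda'$ is at most $C\beta^{-1}\gamma R^4$. Lemma \ref{lem:thin}, with radius $R/2$, now shows that $M$ is $(R/2,\lambda',C\gamma/\beta)$-thin.

(ii) We take $R=s=L$, $\lambda=0$ and $\gamma=\beta^{-48}$. Since $\omega=+1$ on $P_0\times(0,\infty)$, the hypothesis of Proposition \ref{prop:slide} holds, and $D$ is empty for every configuration. The rest of the argument is unchanged.
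\end{proof}

\section{The entropy step: Proof of Proposition \ref{prop:entropy}}\label{sec:entropy}
Let $\lambda=20\delta R$. For an integer $s\in[\lambda,2\lambda]$, we put $N=R+2s$ and consider the thin box
$$B=\{-s<x<R+s,\quad0<y<s,\quad-s<z<R+s\}.$$
We let $W$ be the face $y=-\frac12$ of $\pa B$, so that $(B,W)$ is a walled domain. We let $\Gamma$ be the union of the faces $x=R+s+\frac12$ and $z=R+s+\frac12$. Then $w_\Gamma=N^2+2Ns$. Finally, we set
$$J=\lceil\beta^{-6}R\rceil,\qquad n=\lceil2\lambda\rceil,\qquad T=B\cap\{x+s<N/10,\ z+s<N/10\}.$$
The following lemmas estimate the three ingredients of \eqref{eq:slide}.

\begin{lemma}\label{lem:D}
Outside a negligible event, if $M$ is $(20R,\lambda,\delta^4)$-thin, then $|D|\leq C\delta^2R^2$ for some $s$.
\end{lemma}

\begin{lemma}\label{lem:N}
We have $\N^{1/J}\geq4^{Ns}\exp(-C\beta^{-15}(\log\beta)R^2)$.
\end{lemma}

\begin{lemma}\label{lem:G}
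We have $G\leq4^{Ns}e^{C\eps R^2}\big(e^{-V/(8N)}+e^{-V^{2/3}/4}\big)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
We apply Proposition \ref{prop:slide} with $\gamma=C\delta^2$ and $V=\beta^{-29/2}R^3$. Since $n|\Gamma|\leq C\delta^2R^3$, the exponent in \eqref{eq:slide} is at most $C\beta^{-17}R^2$. The factors $4^{Ns}$ in Lemmas \ref{lem:N} and \ref{lem:G} cancel, and the right-hand side of \eqref{eq:slide} is at most $\exp(-c\beta^{-29/2}R^2)$. We sum over $s$ and use Lemma \ref{lem:D}. Outside a negligible event, in every frame and at every height $k>0$, the set $M\cap Q_{R/50}$ has at most $4V$ sites over
$$\{x>0,\ 0<y\leq\lambda,\ z>0\}.$$
A change of frame gives the same bound over $\{y>0,\ 0<x\leq\lambda,\ z<0\}$.

Any other point of $T_0=\{x,y>0\}$ either belongs to $P_\lambda$, or has two coordinates in $[-\lambda,\lambda]$. Hence
$$|M\cap Q_{R/50}\cap(T_0\times\{k\})|\leq8V+C\delta^4R^3+C\lambda^2R\leq C\beta^{-29/2}R^3.$$
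We conclude by Lemma \ref{lem:thin} with radius $R/100$ and with $0$ in place of $\lambda$, in which case its assumption (b) is void.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:D}]
We work in the frame $(x_{-1},x_1,x_2,x_0)$ and consider the octants
\begin{gather*}
O_1=\{x<-\lambda,\ y>0,\ z>\lambda\},\qquad O_2=\{x>\lambda,\ y>0,\ z>-3\lambda\},\\
O_3=\{x>-3\lambda,\ y>0,\ z>\lambda\}.
\end{gather*}
On each of $O_1\times\RR$, $O_2\times(\lambda,\infty)$ and $O_3\times(\lambda,\infty)$ we have $x_1>0$. We also have, respectively, $x_2,x_3>\lambda$, or $x_{-1},x_0>\lambda$, or $x_0,x_2>\lambda$. By thinness in a frame with height $x_1$, each of these sets contains at most $C\delta^4R^4$ sites of $M\cap Q_{20R}$.

By averaging, there is a layer with at most $C\delta^3R^3$ such sites, at a height in $(-R,0)$ for $O_1$ and in $(\lambda,2\lambda)$ for $O_2$ and $O_3$. We apply Lemma \ref{lem:proj} with radius $10R$. Together with thinness in the present frame, it shows that the part of $M\cap Q_{10R}$ in
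$$\big((P_\lambda\cup O_1)\times(0,\infty)\big)\cup\big((O_2\cup O_3)\times(n,\infty)\big)$$
has a projection $D^*$ with $|D^*|\leq C\delta^3R^3$.

Now $\Gamma\subset O_2\cup O_3$. Apart from the $O(\lambda^2)$ sites with $x\leq\lambda$ and $z\leq\lambda$, the face $x=-s-\frac12$ lies in $O_1$, and the faces $y=s+\frac12$ and $z=-s-\frac12$ lie in $P_\lambda$. So $|D\setminus D^*|\leq C\lambda^2$. The sets $\pa B\setminus W$ are disjoint as $s$ varies. For one of them, $|D|\leq C\delta^3R^3/\lambda+C\lambda^2\leq C\delta^2R^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:N}]
A subset of $B$ is taut if its indicator function is increasing in $x$ and $z$ and decreasing in $y$. It is thus enough to count families $(U_{t,i})$, with $1\leq t\leq s$ and $1\leq i\leq J$, of increasing subsets of an $N\times N$ square which decrease with $t$ and with $i$.

Let $b=\lceil\beta^3\rceil$ and $m=\lfloor N/b\rfloor$. We cut the square into $b\times b$ blocks indexed by $p,q\geq1$, the complete blocks being those with $p,q\leq m$. We let $U_{t,i}$ be the union of all blocks with $p+q>m+t+i$, and of an arbitrary increasing subset of each complete block with $p+q=m+t+i$. Any such choice gives an admissible family.

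For each $(t,i)$ there are at least $N/b-2J$ blocks in which we can choose freely, each with $\binom{2b}{b}\geq4^b/(2b+1)$ possibilities. Consequently
\begin{align*}
J^{-1}\log\N&\geq s\,(N/b-2J)\big(b\log4-\log(2b+1)\big)\\
&\geq Ns\log4-Cs\big(bJ+Nb^{-1}\log b\big).
\end{align*}
Since $s\leq40\beta^{-12}R$, the last term is at most $C\beta^{-15}(\log\beta)R^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:G}]
We identify the sites of each slice $y=t$ with the unit cells of $[0,N]^2$. Given $A\subset B$, the duals of the broken edges of the slice form a graph whose only vertices of odd degree are $(N,0)$ and $(0,N)$. We select in it, by a fixed rule, a self-avoiding path $\zeta_t$ from $(N,0)$ to $(0,N)$. If $\zeta_t$ has $q(\zeta_t)$ steps to the right or down, its length is $2N+2q(\zeta_t)$. We put $\chi(\zeta_t)=1$ if $\zeta_t$ has a vertex in $[0,N/10]^2$, and $\chi(\zeta_t)=0$ otherwise.

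Let $E$ be the set of the other broken edges of the slices. The paths and $E$ determine $A$. Each of the $N^2$ segments in the direction $y$ has a broken edge, so
$$X_\Gamma(A)\geq|E|+2\sum_tq(\zeta_t).$$
If $\chi(\zeta_t)=0$, any site of $A\cap T$ in the slice $t$ is separated from the plus face $x=-s-\frac12$ by an edge of $E$ on its own segment. Therefore
$$|A\cap T|\leq N^2\sum_t\chi(\zeta_t)+NX_\Gamma(A).$$
As $e^{1/4}<4/3$, these two inequalities imply
$$e^{-2\beta X_\Gamma(A)}e^{|A\cap T|/(4N)}\leq e^{-\beta X_\Gamma(A)}\prod_te^{-\beta q(\zeta_t)}(4/3)^{N\chi(\zeta_t)}.$$
We sum over the anchored sets with given paths, by Lemma \ref{lem:cont} (iii), and then over the paths:
\begin{equation}\label{eq:paths}
\sum_Ae^{-2\beta X_\Gamma(A)}e^{|A\cap T|/(4N)}\leq e^{\eps R^2}\Big(\sum_\zeta e^{-\beta q(\zeta)}(4/3)^{N\chi(\zeta)}\Big)^s.
\end{equation}

To count paths, we give weight $\frac12-\eps$ to steps left or up and weight $\eps$ to the others. The paths of a given length have total weight at most one. So there are at most $(\frac12-\eps)^{-2N}(3/\eps)^q$ paths with $q(\zeta)=q$, and
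$$\sum_\zeta e^{-\beta q(\zeta)}\leq2\cdot4^Ne^{C\eps N}.$$
If $\chi(\zeta)=1$, we cut $\zeta$ at a vertex in $[0,N/10]^2$. On the first piece, we use weight $\frac45$ for steps to the left, $\frac1{10}$ for steps up and $\eps$ for the others. For a given cutting point, the number of first pieces with $q$ steps to the right or down is at most
$$(5/4)^N\,10^{N/10}\,(10/\eps)^q\leq(1.6)^N(10/\eps)^q.$$
The second piece is treated symmetrically, and so
$$\sum_{\chi(\zeta)=1}e^{-\beta q(\zeta)}\leq4N^2(1.6)^{2N}\leq3^N.$$
The right-hand side of \eqref{eq:paths} is thus at most $e^{\eps R^2}(3\cdot4^Ne^{C\eps N})^s\leq4^{Ns}e^{C\eps R^2}$. This bounds both terms of $G$.
\end{proof}

\appendix
\section{Closed contours: Proof of Lemma \ref{lem:bub}}
Under $\mu^+_B$, consider the connected components $g$ of the set of broken edges. Each is the edge boundary of a set $\mathrm{Int}\,g\subset B$, with $|\mathrm{Int}\,g|\leq|g|^{3/2}$, and these sets cover the minus sites. Erasing $g_1,\dots,g_m$ shows that they are all present with probability at most $\prod e^{-2\beta|g_i|}$. There are at most $R^3C^\ell$ possible components with $\ell$ edges.

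Let $f(g)=V^{-1/3}\min(|\mathrm{Int}\,g|,V)$, so that $f(g)\leq|g|$. If $\nu_B\geq V$, the sum of $f$ over the components present is at least $V^{2/3}$. Expanding the product $\prod(1+(e^{f(g)}-1))$, we get
\begin{align*}
\mu^+_B\big(e^{\sum f}\big)&\leq\exp\Big(\sum_ge^{-2\beta|g|}\big(e^{f(g)}-1\big)\Big)\\
&\leq\exp\Big(V^{-1/3}\sum_g|g|^{3/2}e^{(1-2\beta)|g|}\Big)\leq\exp\big(V^{-1/3}\eps R^3\big).
\end{align*}
Since $\eps R^3\leq V/2$, the lemma follows from Markov's inequality.\qed

\begin{thebibliography}{99}
\bibitem{AGP} A. Adhikari, R. Gheissari and R. Peled, On the rigidity of sloped height functions in $d\geq3$ and non-crossing surfaces, arXiv:2609.01499.
\bibitem{AD} R. Ahlswede and D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, Z. Wahrsch. Verw. Gebiete 43 (1978).
\bibitem{Ai} M. Aizenman, Translation invariance and instability of phase coexistence in the two-dimensional Ising system, Comm. Math. Phys. 73 (1980).
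\bibitem{Am} A. Ambainis, Polynomial degree vs. quantum query complexity, J. Comput. System Sci. 72 (2006).
\bibitem{vB} H. van Beijeren, Interface sharpness in the Ising system, Comm. Math. Phys. 40 (1975).
\bibitem{Bo} T. Bodineau, Translation invariant Gibbs states for the Ising model, Probab. Theory Related Fields 135 (2006).
\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, Minimal cones and the Bernstein problem, Invent. Math. 7 (1969).
\bibitem{BEF} J. Bricmont, A. El Mellouki and J. Fr\"ohlich, Random surfaces in statistical mechanics: roughening, rounding, wetting, J. Stat. Phys. 42 (1986).
\bibitem{BFL} J. Bricmont, J.-R. Fontaine and J. L. Lebowitz, Surface tension, percolation, and roughening, J. Stat. Phys. 29 (1982).
\bibitem{CK} R. Cerf and R. Kenyon, The low-temperature expansion of the Wulff crystal in the 3D Ising model, Comm. Math. Phys. 222 (2001).
\bibitem{CP} R. Cerf and \'A. Pisztora, Phase coexistence in Ising, Potts and percolation models, Ann. Inst. H. Poincar\'e Probab. Statist. 37 (2001).
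\bibitem{Co} L. Coquille, Examples of DLR states which are not weak limits of finite volume Gibbs measures with deterministic boundary conditions, J. Stat. Phys. 159 (2015).
\bibitem{Do} R. L. Dobrushin, Gibbs state describing coexistence of phases for a three-dimensional Ising model, Theory Probab. Appl. 17 (1972).
\bibitem{DS} R. L. Dobrushin and S. B. Shlosman, The problem of translation invariance of Gibbs states at low temperatures, Soviet Sci. Rev. Sect. C Math. Phys. Rev. 5 (1985).
\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.
\bibitem{Gr} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem{Hi} Y. Higuchi, On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model, in \emph{Random Fields} (Esztergom, 1979), North-Holland, 1981.
\bibitem{JL} J. Jiang and S. Lang, No roughening transition for the Ising model on $\ZZ^d$ with $d\geq4$, arXiv:2611.27805.
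\bibitem{MM} A. Messager and S. Miracle-Sol\'e, Correlation functions and boundary conditions in the Ising ferromagnet, J. Stat. Phys. 17 (1977).
\bibitem{Mo} F. Morgan, The cone over the Clifford torus in $\RR^4$ is $\Phi$-minimizing, Math. Ann. 289 (1991).
\bibitem{Sa} O. Savin, Regularity of flat level sets in phase transitions, Ann. of Math. 169 (2009).
\end{thebibliography}

\end{document}
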